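\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\rbar}{\overline{r}}
\newcommand{\sbar}{\overline{s}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
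\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rec}{rec}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\numberwithin{equation}{section}

\title[Ramanujan and Sato--Tate by reduction to weight two]{The Ramanujan and Sato--Tate conjectures over CM fields by reduction to weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Boxer, Calegari, Gee, Newton and Thorne on the potential automorphy of symmetric powers of rank~$2$ compatible systems over CM fields, and hence of the Ramanujan and Sato--Tate conjectures for Bianchi modular forms. A single congruence with an abelian surface reduces everything to the earlier case of Hodge--Tate weights $\{0,1\}$. The argument does not require the weight to be parallel.
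\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section{Introduction}

For a classical newform of weight $k\ge2$ with Hecke eigenvalues $a_p$, the Ramanujan conjecture bounds the numbers $a_p/2p^{(k-1)/2}$ by~$1$ in absolute value, and the Sato--Tate conjecture describes how they are distributed. Both make sense for a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$ over any number field~$F$. When $F$ is imaginary quadratic, these representations correspond to Bianchi modular forms, and no motives are known to be attached to them in general. The two conjectures were nevertheless proved over all CM fields in weight~$2$ in \cite{ACC}, in parallel weight by Boxer, Calegari, Gee, Newton and Thorne \cite{BCGNT}, and in all regular weights by Matsumoto \cite{Mat}. The purpose of this paper is to give a simpler proof of the last two results.

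\begin{ithm}[Ramanujan conjecture, Theorem~\ref{thm:ram}]\label{A}
Let $F$ be an imaginary CM field and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. Then $\pi_v$ is essentially tempered at every finite place~$v$.
\end{ithm}

\begin{ithm}[Sato--Tate conjecture, Theorem~\ref{thm:st}]\label{B}
If moreover $\pi$ does not have CM, then its normalized Satake parameters are equidistributed in its Sato--Tate group. In particular, if their half-traces are real, these are equidistributed in $[-1,1]$ for the measure $\frac2\pi\sqrt{1-x^2}\,dx$.
\end{ithm}

As in \cite{ACC,BCGNT}, both follow from a statement about compatible systems of Galois representations. The terminology is recalled in \S\ref{ss:cs}.

\begin{ithm}[Potential automorphy of symmetric powers, \S\ref{ss:main}]\label{C}
Let $F$ be a CM field and $\cR$ an irreducible very weakly compatible system of rank~$2$ representations of~$G_F$. Suppose that each set $H_\tau$ of Hodge--Tate weights consists of two distinct integers, and that there is an integer $w$ with $H_{\tau c}=w-H_\tau$ for all~$\tau$. Then $\cR$ is pure of weight~$w$, and for each $n\ge1$ the following hold.
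\begin{enumerate}
\item If $\cR$ is strongly irreducible, then $\Sym^{n-1}\cR|_{G_{F'}}$ is automorphic for some finite CM extension $F'/F$ which is Galois over~$\Q$.
\item Otherwise $\Sym^{n-1}\cR$ is a direct sum of automorphic compatible systems of rank at most~$2$.
\end{enumerate}
\end{ithm}

The case $H_\tau=\{0,m\}$, $w=m$, is \cite[Thm.~7.2.1]{BCGNT}, the precise form of Theorem~C of that paper.

\subsection{The ideas in the proof}
Suppose for now that $H_\tau=\{0,m\}$, and let $r$ be a $p$-adic member of~$\cR$. We go back to the strategy that Barnet-Lamb, Gee and Geraghty \cite{BLGG} used for Hilbert modular forms. One finds a representation $r'\equiv r$ with Hodge--Tate weights $\{0,1\}$, whose symmetric powers are known to be potentially automorphic. Following Harris \cite{Har}, one then chooses congruent characters $\psi,\psi'$ of a cyclic extension of degree~$m$, and compares
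\[
\rho=\Sym^{n-1}r\otimes\Ind\psi\qquad\text{with}\qquad\rho'=\Sym^{n-1}r'\otimes\Ind\psi'.
\]
Locally at $p$, the comparison is modelled on the following identity for characters $x,y$:
\[
\Sym^{n-1}(x^m\oplus y^m)\otimes\Sym^{m-1}(x\oplus y)\cong\Sym^{n-1}(x\oplus y)\otimes\Sym^{m-1}(x^n\oplus y^n).
\]

Over an imaginary CM field this plan meets two obstacles. The first is that the behaviour of a Hecke character at $v\mid p$ determines its behaviour at~$v^c$, whereas $r$ might be ordinary at $v$ and not at~$v^c$. In \cite{BCGNT} this is overcome with an auxiliary Dwork motive and a congruence at a further prime. We instead take a prime $p$ whose Frobenius is complex conjugation, so that $v=v^c$. Then $F_v=\Q_{p^2}$, and there are several non-ordinary shapes for $r|_{G_{F_v}}$, not all of which can be imitated by a Hecke character. Our first observation (Proposition~\ref{prop:local}) is that they need not be. After tensoring, the local representation is connected to a symmetric power of a Barsotti--Tate representation, and by a theorem of Kisin and Gee the non-ordinary Barsotti--Tate representations are all potentially connected to each other.

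\subsection{Complete curves in place of Ihara avoidance}
The second obstacle lies away from~$p$. In \cite{BLGG} the representation $r'$ comes from a Hilbert modular form of controlled level, and there is no such source of lifts over~$F$. One can get $r'$ from a point on a twisted Hilbert modular variety, as in Taylor's work \cite{Tay02} (see also \cite{Sno,AN}), but it will in general acquire monodromy at unknown places. One is then led to Ihara avoidance \cite{Tay08} over a field ramified at~$p$. This is why \cite{BCGNT} proves that the special fibres of weight~$0$ crystalline lifting rings are generically reduced.

Our second observation (Proposition~\ref{prop:surface}) is that the unwanted monodromy can be prevented. A Hilbert modular surface is compactified by finitely many points, so it contains many complete curves. Applying Moret-Bailly's theorem to such a curve, we can prescribe the potential reduction type of an abelian surface at \emph{every} finite place. Then $\rho$ and $\rho'$ lie on the same local components everywhere, and the minimal case of the Calegari--Geraghty method \cite{CG} is enough.

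\subsection{The work of Matsumoto, and the results that we use}
Primes whose Frobenius is complex conjugation were used before by Matsumoto \cite{Mat}; the possibility is also raised, and set aside, in \cite[\S1.1]{BCGNT}. Matsumoto also uses a minimal lifting theorem, and Theorem~\ref{thm:alt} below is in essence an easy case of his. His route is otherwise different. He induces to the maximal totally real subfield, constructs polarized lifts using \cite{BLGGT}, and keeps track of monodromy operators by means of parahoric level structures. He needs to know beforehand how complex conjugation acts on the coefficients of~$\cR$. This is available when $\cR$ is automorphic or pure, and as he points out, his method does not prove the purity assertion of \cite[Thm.~C]{BCGNT}. To our knowledge that assertion is new for compatible systems of non-parallel weight.

We take two substantial results about CM fields from the literature, in addition to the patching formalism of \cite{ACC,MT}. One is the case $H_\tau=\{0,1\}$ of Theorem~\ref{C}, from \cite{ACC}; its proof does use the Dwork family, and Ihara avoidance in the Fontaine--Laffaille and ordinary settings. The other is the local-global compatibility theorem of Caraiani and Newton \cite{CN}. Both precede \cite{BCGNT} and are quoted there too. We use no result of \cite{BCGNT} or \cite{Mat}. In particular, the Breuil module computations, the Emerton--Gee stack, the study of the non-self-dual Dwork family and the $p$-$q$-$r$ switch of \cite{BCGNT} are not needed. The deductions of purity and of Theorems~\ref{A} and~\ref{B} from potential automorphy are the standard ones.

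\subsection{Notation}
CM fields are either imaginary or totally real, $c$ is complex conjugation, and $F^+$ is the maximal totally real subfield of~$F$. Frobenius elements are geometric, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight~$-1$. A $p$-adic representation of dimension $n$ has \emph{weight~$0$} if its Hodge--Tate weights are $\{0,\dots,n-1\}$ at every embedding. We write $\rho_v$ for $\rho|_{G_{F_v}}$, and a bar denotes reduction modulo the maximal ideal.

Let $\iota:\Qpbar\cong\C$, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$ of weight~$\mu$, with $F$ a CM field. We write $r_\iota(\pi)$ for the associated Galois representation, and we call representations of this form \emph{automorphic}. For $\tau:F\to\Qpbar$ we put $H_\tau(\pi)=\{\mu_{\iota\tau,i}+n-i\}_{i=1}^n$. By Varma's theorem \cite[Thm.~1]{Var}, for every $v\nmid p$ we have
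\begin{equation}\label{eq:varma}
\iota\mathrm{WD}(r_\iota(\pi)_v)^{\mathrm{ss}}\cong\rec_{F_v}(\pi_v\otimes|\det|^{(1-n)/2})^{\mathrm{ss}}.
\end{equation}
We say that $\pi$ is \emph{potentially unramified} at $v$ if $\rec_{F_v}(\pi_v)$ has zero monodromy operator.

\section{Components of local lifting rings}

We use the relation $\sim$ (``connects to'') of \cite[\S\S1.3--1.4]{BLGGT}. Let $K/\Q_l$ be finite and let $s_1,s_2:G_K\to\GL_n(\Zpbar)$. If $l\ne p$, then $s_1\sim s_2$ means that $\sbar_1\cong\sbar_2$ and that $s_1,s_2$ lie on a common irreducible component of the geometric generic fibre of the lifting ring. If $l=p$, one asks that they be crystalline with the same Hodge--Tate weights, and uses the crystalline lifting ring. The relation does not depend on the choice of bases, and it is preserved by restriction to open subgroups.

\subsection{Places above $p$}
Let $p$ be odd and $K/\Q_p$ finite. In this subsection, a representation is a potentially crystalline $\Qpbar$-representation of some open subgroup of~$G_K$. Write $s_1\approx s_2$ if invariant lattices in $s_1$ and $s_2$ satisfy $\sim$ on some smaller open subgroup. Call a two-dimensional representation of weight~$0$ \emph{ordinary} if its restriction to some open subgroup contains an unramified line. We need the following facts.

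\begin{enumerate}
\item[(L1)] The relation $\approx$ is an equivalence relation. It does not depend on the lattices, and it is compatible with direct sums, tensor products and symmetric powers.
\item[(L2)] We have $s\approx s^{\mathrm{ss}}$. Characters with the same Hodge--Tate weights are equivalent under~$\approx$.
\item[(L3)] Suppose that $K/\Q_p$ is unramified, and that $s$ is a crystalline representation of $G_K$ with each $\HT_\tau(s)$ contained in an interval $[a_\tau,a_\tau+p-2]$. Then $s$ is equivalent under $\approx$ to a sum of characters.
\item[(L4)] If $U,V$ are two-dimensional of weight~$0$, and are both ordinary or both non-ordinary, then $U\approx V$.
\end{enumerate}

For the first three, see \cite[\S1.4]{BLGGT}, in particular the proof of Lemma~1.4.1 and Lemma~1.4.3. (Symmetric powers are handled like tensor products: a morphism of lifting spaces carries each irreducible component into an irreducible component.) The ordinary case of (L4) follows from (L2). The non-ordinary case is the connectedness theorem of Kisin \cite[Cor.~2.5.16]{Kis09}, extended to arbitrary residue fields by Gee \cite{Gee}, applied over a field where both representations are crystalline and residually trivial.

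By a \emph{diagonal} representation we mean a sum of two characters $U=x\oplus y$ which has weight~$0$. It is ordinary if and only if $\HT_\tau(x)$ is independent of~$\tau$. Put $U^{[b]}=x^b\oplus y^b$. Division with remainder gives
\begin{equation}\label{eq:identity}
\Sym^{a-1}U^{[b]}\otimes\Sym^{b-1}U\cong\Sym^{ab-1}U\qquad(a,b\ge1).
\end{equation}

\begin{lemma}\label{lem:FL}
Let $K/\Q_p$ be unramified and let $1\le m\le p-2$. Let $r$ be a two-dimensional crystalline representation of $G_K$ with $\HT_\tau(r)=\{a_\tau,a_\tau+m\}$ for all~$\tau$, and let $\alpha$ be a crystalline character with weights~$a_\tau$. Then $r\approx\alpha\otimes V^{[m]}$ for some diagonal~$V$.
\end{lemma}

\begin{proof}
By (L3) we have $r\approx\alpha\otimes(\chi_1\oplus\chi_2)$, where at each embedding one of the $\chi_i$ has weight~$0$ and the other has weight~$m$. Choose crystalline characters $x,y$ whose weights are those of $\chi_1,\chi_2$ divided by~$m$, and apply (L2).
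\end{proof}

Fix integers $n,d\ge1$. For $m\mid d$ and $U=x\oplus y$ diagonal, put
\begin{equation}\label{eq:Am}
A_m(U)=\Sym^{m-1}U\otimes\Sym^{d/m-1}U^{[nm]}=\bigoplus_{j=1}^d x^{e_{m,j}}y^{e_m-e_{m,j}}.
\end{equation}
Here $e_m=nd-1-(n-1)m$, and the integers $e_{m,j}$, listed in some fixed order, do not depend on~$U$. The point of the next proposition is that $U$ and $V$ may be different.

\begin{prop}\label{prop:local}
Let $U,V$ be diagonal, and both ordinary or both non-ordinary. If $m\mid d$ and $r\approx\alpha\otimes V^{[m]}$ for a character~$\alpha$, then
\[
\Sym^{n-1}r\otimes\alpha^{1-n}\otimes A_m(U)\approx\Sym^{nd-1}U.
\]
\end{prop}

\begin{proof}
Write $W=\Sym^{d/m-1}U^{[nm]}$. By (L4) we have $U\approx V$. Using this twice, and \eqref{eq:identity} twice, we see that the left hand side is equivalent to
\begin{align*}
\Sym^{n-1}V^{[m]}\otimes\Sym^{m-1}U\otimes W
&\approx\Sym^{n-1}V^{[m]}\otimes\Sym^{m-1}V\otimes W\\
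&\cong\Sym^{nm-1}V\otimes W\\
&\approx\Sym^{nm-1}U\otimes W\cong\Sym^{nd-1}U.\qedhere
\end{align*}
\end{proof}

\subsection{Places away from $p$}
Here only the presence or absence of monodromy matters.

\begin{lemma}\label{lem:away}
Let $K/\Q_l$ be finite with $l\ne p$. Let $s_1,s_2:G_K\to\GL_2(\Zpbar)$ be continuous, and suppose that both or neither are potentially unramified. Let $t_1,t_2:G_K\to\GL_d(\Zpbar)$ be potentially unramified. Then, after a finite extension of~$K$,
\[
\Sym^{n-1}s_1\otimes t_1\sim\Sym^{n-1}s_2\otimes t_2.
\]
\end{lemma}

\begin{proof}
All four representations are defined over the ring of integers $\cO$ of a finite extension of~$\Q_p$, with uniformizer~$\varpi$. Enlarge $K$ so that they and $\varepsilon$ are trivial modulo~$\varpi$, and so that inertia acts unipotently. Two unramified lifts of the trivial representation are specializations of the unramified family $\mathrm{Frob}\mapsto1+(X_{ij})$ over $\cO\llbracket X_{ij}\rrbracket$. If the $s_i$ are ramified, then in suitable bases
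\[
s_i=\chi_i\otimes\begin{pmatrix}\varepsilon&\varpi c_i\\0&1\end{pmatrix}
\]
with $\chi_i$ unramified and $c_i\in Z^1(G_K,\cO(1))$. Both are then specializations of
\[
\chi\otimes\begin{pmatrix}\varepsilon&T_1c_1+T_2c_2\\0&1\end{pmatrix}
\]
over $\cO\llbracket T_0,T_1,T_2\rrbracket$, where $\chi$ is unramified with $\chi(\mathrm{Frob})=1+T_0$. In either case, the two representations in the statement are specializations of one lift over a power series ring, so they lie on a common component.
\end{proof}

\section{A minimal automorphy lifting theorem in weight $0$}

\subsection{Preliminaries}
We first recall two standard tools.

\begin{lemma}[{\cite[Lem.~4.1.2]{CHT}}]\label{lem:fields}
Let $D$ be a number field, and for finitely many primes $l$ let $K_l/\Q_l$ be a finite Galois extension. There is a totally real soluble Galois extension $F^\dagger/\Q$, linearly disjoint from~$D$, whose completions above each of these $l$ are isomorphic to~$K_l$.
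\end{lemma}

\begin{lemma}[{\cite[Prop.~6.5.13]{ACC}}]\label{lem:bc}
Let $F'/F$ be a soluble Galois extension of CM fields, and let $\rho:G_F\to\GL_n(\Qpbar)$ have irreducible restriction to~$G_{F'}$. Then $\rho$ is automorphic if and only if $\rho|_{G_{F'}}$ is. The weight and the local Langlands parameters over $F'$ are the restrictions of those over~$F$.
\end{lemma}

The next lemma is the usual ingredient of Harris's trick; compare \cite{Har,BLGG}.

\begin{lemma}\label{lem:ind}
Let $L/F$ be a cyclic extension of imaginary CM fields, and let $s:G_L\to\GL_n(\Qpbar)$ be such that $\rho=\Ind_{G_L}^{G_F}s$ is irreducible.
\begin{enumerate}
\item Suppose that $s\cong r_\iota(\pi_1)$, and that for each $\tau:F\to\Qpbar$ the sets $H_{\tau'}(\pi_1)$ with $\tau'|_F=\tau$ are disjoint. Then $\rho\cong r_\iota(\pi)$, where $H_\tau(\pi)$ is their union.
\item If $\rho\cong r_\iota(\pi)$, then $s\cong r_\iota(\pi_1)$ for some~$\pi_1$.
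\end{enumerate}
In both cases $\pi$ is potentially unramified at $v$ if and only if $\pi_1$ is potentially unramified at all places above~$v$.
\end{lemma}

\begin{proof}
Inducing in stages, we may assume that $[L:F]=l$ is prime. Let $\kappa$ be a non-trivial character of $\Gal(L/F)$. By \cite[Ch.~3, Thms.~4.2 and~5.1]{AC}, cuspidal $\pi$ on $\GL_{nl}(\A_F)$ with $\pi\cong\pi\otimes\kappa$ correspond to free $\Gal(L/F)$-orbits of cuspidal $\pi_1$ on $\GL_n(\A_L)$ through the relation
\[
\mathrm{BC}_{L/F}\bigl(\pi\otimes|\det|^{(1-nl)/2}\bigr)=\boxplus_\sigma\,\pi_1^\sigma\otimes|\det|^{(1-n)/2},
\]
which holds for the Langlands parameters at all places. This gives the statements on weights and monodromy, and shows that $\pi_1$ is regular algebraic if $\pi$ is. It also gives $r_\iota(\pi)|_{G_L}\cong\bigoplus_\sigma r_\iota(\pi_1^\sigma)$. Part~(1) follows by Frobenius reciprocity. In part~(2) we have $\pi\cong\pi\otimes\kappa$ by strong multiplicity one, and the irreducible constituent $s$ of $\rho|_{G_L}$ must be one of the $r_\iota(\pi_1^\sigma)$.
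\end{proof}

\begin{df}\label{df:large}
Let $F/\Q$ be Galois. We say that $\rhobar:G_F\to\GL_n(\Fpbar)$ has \emph{large image} if:
\begin{enumerate}
\item[(a)] $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible, and
\item[(b)] there is $\sigma\in G_F$ with $\epsbar(\sigma)\ne1$ such that $\rhobar(g\sigma g^{-1})$ is scalar for every $g\in G_\Q$.
\end{enumerate}
\end{df}

Let $D/\Q$ be a finite Galois extension containing $F(\zeta_p)$, with $\rhobar(G_D)=1$. Both conditions depend only on the image of $G_F$ in $\Gal(D/\Q)$. They therefore persist over any Galois extension $F'/\Q$ with $F'\cap D=F$.

If $p>2n+1$, then (a) implies that $\rhobar(G_{F(\zeta_p)})$ is adequate \cite[Thm.~A.9]{Tho}. Condition (b) implies that $\zeta_p\notin F$. It also implies that $\rhobar$ is decomposed generic in the sense of \cite[Def.~4.3.1]{ACC}. Indeed, a prime $l$ with Frobenius $\sigma$ in $\Gal(D/\Q)$ splits completely in~$F$, and at each $v\mid l$ all ratios of eigenvalues of $\rhobar(\mathrm{Frob}_v)$ equal $1\not\equiv l\pmod p$.

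Finally we recall the theorem of Caraiani and Newton. Let $E/\Q_p$ be a large finite extension with ring of integers~$\cO$. Let $F$ be an imaginary CM field, Galois over~$\Q$, and let $S$ be a finite $c$-stable set of finite places containing those above~$p$. Assume that:
\begin{enumerate}
\item[(F1)] each prime which ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of~$F$;
\item[(F2)] $F^+$ has at least five places above~$p$.
\end{enumerate}
Let $K=\prod_vK_v\subset\GL_n(\widehat\cO_F)$ be a neat open subgroup, with $K_v=\GL_n(\cO_{F_v})$ if $v\notin S$ or $v\mid p$. Let $X_K$ be the associated locally symmetric space, and let $\TT^S(K)$ be the $\cO$-algebra generated by the Hecke operators outside $S$ acting on $R\Gamma(X_K,\cO)$.

\begin{thm}[{\cite[Thm.~4.2.15]{CN}}]\label{thm:CN}
Let $\m\subset\TT^S(K)$ be a maximal ideal whose Galois representation $\rhobar_\m$ is absolutely irreducible and decomposed generic. There is an ideal~$J$, nilpotent of order bounded in terms of $n$ and $[F:\Q]$, and a lift $\rho_\m:G_{F,S}\to\GL_n(\TT^S(K)_\m/J)$ of $\rhobar_\m$ whose Frobenius characteristic polynomials are the Hecke polynomials. For each $v\mid p$, the map classifying $\rho_{\m,v}$ factors through the weight~$0$ crystalline lifting ring.
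\end{thm}

\subsection{The lifting theorem}
The proof of the following theorem is the method of \cite{CG} in its most basic form, with one patched complex. Only generic fibres of local lifting rings play a role.

\begin{thm}\label{thm:alt}
Let $F$ be an imaginary CM field, Galois over~$\Q$. Let $n\ge2$ and $p>2n+1$, and let $\rho,\rho':G_F\to\GL_n(\Zpbar)$ be continuous and unramified almost everywhere. Suppose that:
\begin{enumerate}
\item $\rhobar\cong\rhobar'$, and this representation has large image;
\item $\rho'\cong r_\iota(\pi)$, where $\pi$ has weight~$0$ and is potentially unramified above~$p$;
\item for $v\mid p$, both $\rho_v$ and $\rho'_v$ are potentially crystalline of weight~$0$, and $\rho_v\approx\rho'_v$;
\item for $v\nmid p$, the Weil--Deligne representation of $\rho'_v$ is pure, and $\rho_v\sim\rho'_v$ after a finite extension of~$F_v$.
\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ is automorphic, and $\Pi$ is potentially unramified wherever $\pi$ is.
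\end{thm}

\begin{proof}
Fix a place $v_0$ at which $\pi$ is potentially unramified. Since $\Pi$ is unique if it exists, it suffices to construct it and to check the last assertion at~$v_0$.

\emph{Base change.} By Lemma~\ref{lem:bc} we may replace $F$ by a soluble CM extension, Galois over~$\Q$, over which $\rhobar$ still has large image. Using Lemma~\ref{lem:fields}, we arrange that $\rho_v\sim\rho'_v$ for all finite~$v$, and that each $\pi_v$ has an Iwahori-fixed vector. (The first condition is automatic where $\rho$ and $\rho'$ are unramified.) Then $\pi$ is unramified above $p$ and~$v_0$. Adjoining three real quadratic fields in which $p$ splits gives (F2). Adjoining three imaginary quadratic fields, as in \cite[\S6.5.12]{ACC}, gives (F1) for the set of all places above $p$ and above the primes where $\rho$ or $\pi$ ramifies.

Let $S$ be the union of this set and the set of places above two auxiliary primes, which split completely in $F$ and do not lie below~$v_0$. Let $K_v$ be the pro-$v$ Iwahori subgroup at the auxiliary places, the Iwahori subgroup where $\pi$ ramifies, and $\GL_n(\cO_{F_v})$ elsewhere. Then $K$ is neat.

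Put $l_0=n[F^+:\Q]-1$. By \cite[Thm.~2.4.10]{ACC}, $\pi$ contributes to $H^*(X_K,\cO)_\m[1/p]$ for a maximal ideal $\m$ with $\rhobar_\m\cong\rhobar$. Moreover these groups vanish outside a range of degrees $[q_0,q_0+l_0]$, and each system of Hecke eigenvalues in them comes from a cuspidal $\Pi$ of weight~$0$ with $\Pi^K\ne0$. So we need only show that the eigenvalues determined by $\rho$ occur there.

\emph{Local rings.} We may assume that $\rho,\rho'$ take values in $\GL_n(\cO)$ and that $\rhobar=\rhobar'$. Let $R_v$ be the weight~$0$ crystalline lifting ring if $v\mid p$, and the unrestricted lifting ring at the other $v\in S$. Let $R_\cS$ be the corresponding global deformation ring, and put $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$.

For $v\mid p$, the ring $R_v[1/p]$ is formally smooth of dimension $n^2+\binom n2[F_v:\Q_p]$, by \cite[Thm.~3.3.8]{Kis08}. For $v\nmid p$ it has dimension~$n^2$, by \cite[\S1.3]{BLGGT}. It is formally smooth at~$\rho'_v$, because $H^2(F_v,\ad\rho'[1/p])$ is dual to $H^0(F_v,\ad\rho'(1)[1/p])$, which vanishes by purity. Hence $\rho'$ lies on a unique irreducible component of $\Spec R^{\mathrm{loc}}[1/p]$. For $E$ large, a product of components of the $\Spec R_v[1/p]$ is irreducible \cite[Lem.~3.3]{BLGHT}, so this component also contains~$\rho$.

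\emph{Patching.} We apply the construction of \cite[\S\S6.4--6.5]{ACC}, with the Taylor--Wiles data for adequate image of \cite[\S\S6--8]{MT}. The local conditions at $S$ enter that construction in just one way: the Galois representations valued in the Hecke algebras at the Taylor--Wiles levels must satisfy them, modulo ideals of bounded nilpotence degree. At $v\nmid p$ we have imposed no condition. At $v\mid p$ this is Theorem~\ref{thm:CN}, which applies at each such level because the Taylor--Wiles places lie above primes split in an imaginary quadratic subfield. For a sufficiently large integer~$q$, the output is as follows.
\begin{itemize}
\item A power series ring $S_\infty$ over $\cO$ in $\delta=q+n^2|S|-1$ variables, with augmentation ideal~$\fa$, and a perfect complex $C_\infty$ of $S_\infty$-modules. Up to shift, $C_0=C_\infty\otimes^{\mathbf L}_{S_\infty}S_\infty/\fa$ is the $\cO$-dual of $R\Gamma(X_K,\cO)_\m$.
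\item A commutative $S_\infty$-subalgebra $T_\infty\subset\End_{\mathbf D(S_\infty)}(C_\infty)$, which acts on $C_0$ through a map $T_\infty\to\TT^S(K)_\m$.
\item A power series ring $R_\infty$ over $R^{\mathrm{loc}}$ in $q-n^2[F^+:\Q]$ variables, with an $S_\infty$-algebra structure. There are surjections $R_\infty/\fa\to R_\cS$ and $R_\infty\to T_\infty/I_\infty$, the second being $S_\infty$-linear with $I_\infty$ nilpotent. They induce the same map $R_\infty\to\TT^S(K)_\m^{\mathrm{red}}$.
\end{itemize}
Adding up the dimensions above gives $\dim R_\infty[1/p]=\delta-l_0$.

\emph{Conclusion.} View $\Spec T_\infty$ as a closed subset of $\Spec R_\infty$. It is the support of $H^*(C_\infty)$, since an endomorphism of a bounded complex which vanishes on cohomology is nilpotent. Let $z,z'$ be the points of $\Spec R_\infty[1/p]$ given by $\rho,\rho'$. Both lie above~$\fa$, and $z'\in\Spec T_\infty$.

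The localization $\Lambda=(S_\infty)_\fa$ is a regular local ring of dimension $\delta$ with residue field~$E$. As the cohomology of $C_0[1/p]$ lies in $l_0+1$ consecutive degrees, $C_\infty\otimes\Lambda$ is represented by a complex of finite free $\Lambda$-modules in those degrees. Its cohomology is non-zero, and has support of dimension at most $\dim R_\infty[1/p]=\delta-l_0$. By \cite[Lem.~6.2]{CG}, the cohomology is therefore a single module~$\mathcal M$, placed in the top degree, of depth $\delta-l_0$ over~$\Lambda$.

It follows that the non-zero module $\mathcal M_{z'}$ has support of dimension at least $\delta-l_0$. So $\Spec T_\infty$ contains an irreducible component of $\Spec R_\infty[1/p]$ through~$z'$. There is only one such component, and it contains~$z$. Thus $\mathcal M_z\ne0$. By Nakayama's lemma, $z$ is in the support of $\mathcal M/\fa\mathcal M$, which is the top cohomology group of $C_0[1/p]$. This is what we needed.
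\end{proof}

\section{Abelian surfaces with prescribed reduction everywhere}

\subsection{Reduction types}
Let $p\ge3$. Choose a prime $\ell\equiv1\pmod4$ such that $p$ is inert in $N=\Q(\sqrt\ell)$, and identify $\cO_N\otimes\Z_p$ with $\Z_{p^2}\subset\Zpbar$. By an \emph{RM surface} we mean an abelian surface $B$ with an action of $\cO_N$ and an $\cO_N$-linear principal polarization. The fundamental unit of $N$ has norm~$-1$, so the different of $N$ has a totally positive generator~$\gamma$. For any elliptic curve~$\mathcal E$, the positive unimodular form $\mathrm{tr}(ab/\gamma)$ on $\cO_N$ then makes $\mathcal E\otimes\cO_N\cong\mathcal E^2$ into an RM surface.

Let $B$ be an RM surface over a finite extension of~$\Q_l$. The ring $\cO_N$ acts on the character group of the toric part of its potential semistable reduction, so this group has rank $0$ or~$2$. We call $B$ \emph{good} or \emph{toric} accordingly. We call a good $B$ \emph{ordinary} or \emph{supersingular} if its potential reduction is so.

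Let $\cA^*$ be the minimal compactification over $\Z$ of the coarse moduli scheme $\cA$ of principally polarized abelian surfaces \cite[Thm.~V.2.3]{FC}. It is projective over~$\Z$, and its geometric points correspond to principally polarized abelian varieties of dimension at most~$2$. The moduli point of $B$ specializes to the point given by the abelian part of its potential semistable reduction. In particular the four properties just defined depend only on this specialization, and each fibre of $\cA^*$ has a single point to which all toric $B$ specialize.

\subsection{An application of Moret-Bailly's theorem}
We use the theorem of \cite{MB} in the following form, which is a case of \cite[Prop.~3.1.1]{BLGGT}.

\begin{thm}\label{thm:MB}
Let $T/\Q$ be a smooth geometrically connected variety with $T(\R)\ne\emptyset$, and let $D$ be a number field. For finitely many primes~$l$, let $K_l/\Q_l$ be a finite Galois extension and $\Omega_l\subset T(K_l)$ a non-empty, open, Galois-stable subset. Then there are a totally real finite Galois extension $F^\dagger/\Q$, linearly disjoint from~$D$, and a point $P\in T(F^\dagger)$ with the following property: for each of these~$l$, every completion of $F^\dagger$ above $l$ is isomorphic to~$K_l$, and the resulting image of $P$ lies in~$\Omega_l$.
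\end{thm}

\begin{prop}\label{prop:surface}
Let $F$ be an imaginary CM field, Galois over~$\Q$, and let $D/F$ be a finite extension. Let $\sbar:G_F\to\GL_2(\F_{p^2})$ be continuous with determinant~$\epsbar^{-1}$. Give each finite place $v$ of $F$ a type: ordinary or supersingular if $v\mid p$, and good or toric if $v\nmid p$, with only finitely many places toric.

Then there are a finite CM extension $F'/F$, Galois over $\Q$ and linearly disjoint from $D$ over~$F$, and an RM surface $B/F'$ such that:
\begin{enumerate}
\item $H^1(B_{\overline F},\F_p)\cong\sbar|_{G_{F'}}$ as $\F_{p^2}[G_{F'}]$-modules;
\item at every finite place of~$F'$, the surface $B$ has the type of the place of $F$ below it.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an isomorphism $\wedge^2\sbar^\vee\cong\F_{p^2}(1)$. Let $Y/F$ be the fine moduli space of RM surfaces $B$ together with an $\cO_N$-linear isomorphism $B[p]\cong\sbar^\vee$ which carries the ($\F_{p^2}$-bilinear) Weil pairing to this form. It is a twist of a Hilbert modular surface of full level~$p$, and is smooth and geometrically connected; see \cite{Rap} and \cite[\S1]{Tay02}. Its Baily--Borel compactification $Y^*=\operatorname{Proj}\bigoplus_kH^0(Y,\omega^{k})$ is a normal projective surface over~$F$, in which the complement of $Y$ is a finite set of cusps. The forgetful map $Y\to\cA_F$ has finite fibres.

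\emph{The curve.} For each $v$ which divides $p$ or is toric, choose an elliptic curve $\mathcal E_v/\overline F$ with ordinary, supersingular or multiplicative reduction, as required, at some place above~$v$. Then $\mathcal E_v\otimes\cO_N$, with any level structure, defines a closed point $y_v\in Y$. By Bertini's theorem \cite{KA}, a general hypersurface section of $Y^*$ of large degree, defined over $F$ and passing through the finitely many~$y_v$, is smooth and misses the cusps. It is geometrically connected, being an ample divisor. We have thus found a smooth, projective, geometrically connected curve $C\subset Y$ containing the~$y_v$.

Let $\mathcal C$ be the closure of the image of $C$ in $\cA^*_{\cO_F}$. It is flat and projective over~$\cO_F$, with one-dimensional fibres. We make two claims.
\begin{enumerate}
\item[(i)] \emph{For every~$v$, some point of $C(\overline F_v)$ has the type of~$v$.} If $v\mid p$ or $v$ is toric, such a point lies over~$y_v$. Otherwise, choose a closed point of the fibre of $\mathcal C$ at $v$ other than the one to which toric surfaces specialize. By flatness it is the specialization of a point of $C(\overline F_v)$. That point is not toric, so it is good.
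\item[(ii)] \emph{For all but finitely many~$v$, every point of $C(\overline F_v)$ is good.} Indeed, since $C$ is complete, the closed subset $\mathcal C\cap(\cA^*\smallsetminus\cA)$ has empty generic fibre. It therefore lies over finitely many places.
\end{enumerate}

\emph{The point.} Put $T=\Res_{F/\Q}C$. Since $F$ is totally imaginary, $T(\R)\ne\emptyset$. Consider the finitely many primes $l$ below the places which divide~$p$, are toric, or are exceptions to~(ii). For each, take a finite Galois extension $K_l/\Q_l$ which splits $F$ and over which the points in (i) are defined for all $v\mid l$. Then
\[
T(K_l)=\prod_{\tau:F\to K_l}(C\otimes_{F,\tau}K_l)(K_l).
\]
Let $\Omega_l$ be the set of points whose $\tau$-component has the type of the place induced by~$\tau$, for every~$\tau$. It is Galois-stable, it is non-empty by~(i), and it is open because specialization to $\cA^*$ is locally constant. Theorem~\ref{thm:MB} gives a field $F^\dagger$ and a point of $T(F^\dagger)=C(F')$, where $F'=FF^\dagger$. The corresponding surface $B$ has the required type above these primes~$l$, and it is good at all other places by~(ii).
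\end{proof}

\section{Automorphy of compatible systems}

\subsection{Compatible systems}\label{ss:cs}
We follow \cite[\S7.1]{ACC}. A \emph{very weakly compatible system} of rank $n$ is a tuple $\cR=(M,S,\{Q_v\},\{r_\lambda\},\{H_\tau\})$. Here $M$ is a number field, $S$ is a finite set of finite places of~$F$, and $Q_v\in M[X]$ for $v\notin S$. For each $\tau:F\to\overline M$ we have a multiset $H_\tau$ of $n$ integers. For each finite place $\lambda$ of~$M$, above a prime~$l$, we have a continuous semisimple representation $r_\lambda:G_F\to\GL_n(\overline M_\lambda)$. The requirements are:
\begin{itemize}
\item if $v\notin S$ and $v\nmid l$, then $r_\lambda$ is unramified at~$v$, with Frobenius characteristic polynomial~$Q_v$;
\item for $l$ in a set of density one, $r_\lambda$ is crystalline above $l$ with weights~$H_\tau$;
\item for every~$\lambda$, the character $\det r_\lambda$ has weights $\sum_{h\in H_\tau}h$.
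\end{itemize}

The system is \emph{irreducible} if $r_\lambda$ is irreducible for all $\lambda$ above a set of primes of density one. It is \emph{strongly irreducible} if this remains true over every finite extension of~$F$. It is \emph{pure of weight~$w$} if $H_{\tau c}=w-H_\tau$ for all~$\tau$, and for $v\notin S$ the roots of $Q_v$ have absolute value $q_v^{w/2}$ under every complex embedding. It is \emph{automorphic} if there is a regular algebraic cuspidal $\pi$ such that, for every $v\notin S$, $\pi_v$ is unramified and $\rec_{F_v}(\pi_v\otimes|\det|^{(1-n)/2})(\mathrm{Frob}_v)$ has characteristic polynomial~$Q_v$. This refers to an embedding $M\to\C$, but by \cite[Thm.~3.13]{Clo} it holds for all embeddings if it holds for one.

\begin{lemma}[{\cite[Lems.~7.1.1--7.1.3]{ACC}}]\label{lem:rank2}
Let $\cR$ have rank~$2$ and distinct Hodge--Tate weights.
\begin{enumerate}
\item If one $r_\lambda$ is irreducible, then all are.
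\item If $\cR$ is irreducible, then either it is strongly irreducible, or it is induced from the compatible system of an algebraic Hecke character of a quadratic extension.
\item If $\cR$ is strongly irreducible, then for $l$ in a set of density one and all $\lambda\mid l$, the image of $\rbar_\lambda$ contains a conjugate of $\SL_2(\F_l)$.
\end{enumerate}
\end{lemma}

In the strongly irreducible case, part (1) shows that the Zariski closure of the image of each $r_\lambda$ contains~$\SL_2$. Thus $\Sym^{n-1}r_\lambda$ is irreducible on every open subgroup. The result to which we shall reduce is the following.

\begin{thm}[{\cite[Thm.~7.1.11]{ACC}}]\label{thm:ACC}
Let $F$ be a CM field, Galois over~$\Q$, and let $D/F$ be a finite Galois extension. Let $\cR$ be a strongly irreducible very weakly compatible system of rank~$2$ with all $H_\tau=\{0,1\}$, and let $n\ge2$. There is a finite CM extension $F'/F$, Galois over $\Q$ and linearly disjoint from $D$ over~$F$, such that $\Sym^{n-1}\cR|_{G_{F'}}$ is automorphic, of weight~$0$.
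\end{thm}

(The automorphic representation is constructed there in weight~$0$. Its weight can also be read off from the Hodge--Tate weights, by \cite[Thm.~4.3.1]{CN}.)

\subsection{The potential automorphy theorem}\label{ss:main}
We now prove part (1) of Theorem~\ref{C}, and then deduce the rest.

\begin{thm}\label{thm:main}
Let $F$ be a CM field and $\cR$ a strongly irreducible very weakly compatible system of rank~$2$. Suppose that $H_\tau=\{a_\tau,a_\tau+m_\tau\}$ with $m_\tau\ge1$, and that $H_{\tau c}=w-H_\tau$ for all~$\tau$. Then for each $n\ge1$ there is a finite CM extension $F'/F$, Galois over~$\Q$, such that $\Sym^{n-1}\cR|_{G_{F'}}$ is automorphic.
\end{thm}

\begin{proof}
The hypothesis on the weights says that
\begin{equation}\label{eq:weights}
m_{\tau c}=m_\tau,\qquad a_\tau+a_{\tau c}+m_\tau=w.
\end{equation}
We may assume that $n\ge2$, that $F$ is imaginary and Galois over~$\Q$, and that $M$ is Galois over $\Q$ and contains~$F$. Let $d$ be the least common multiple of the~$m_\tau$. Let $L_0/\Q$ be a totally real cyclic extension of degree~$d$, linearly disjoint from~$F$.

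\medskip
\emph{Step 1: the prime.} By Lemma~\ref{lem:rank2} and the Chebotarev density theorem, there is a prime $p>2nd+1$ with the following properties.
\begin{itemize}
\item It is unramified in~$ML_0$, and its Frobenius elements in $\Gal(ML_0/\Q)$ are the complex conjugations.
\item For $\lambda\mid p$, the representation $r_\lambda$ is crystalline with weights~$H_\tau$, and the image of $\rbar_\lambda$ contains a conjugate of $\SL_2(\F_p)$.
\end{itemize}
Fix $\lambda\mid p$ and $\iota:\overline M_\lambda=\Qpbar\cong\C$, and put $r=r_\lambda$. The residue field of $\lambda$ is~$\F_{p^2}$, so we may take $r$ to have values in $\GL_2(\Zpbar)$ and $\rbar$ in $\GL_2(\F_{p^2})$. Let $\Sigma\subset S$ be the set of places not dividing $p$ at which $r$ is not potentially unramified.

Each place $u\mid p$ of $F$ has $F_u=\Q_{p^2}$, and is induced by a pair of embeddings $\{\tau,\tau c\}$. By \eqref{eq:weights} they have the same value $m_u$ of~$m_\tau$. So Lemma~\ref{lem:FL} applies, and we fix a diagonal $V_u$ with
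\[
r_u\approx\alpha_u\otimes V_u^{[m_u]},
\]
where $\alpha_u$ has weights~$a_\tau$. Give $u$, and all places above it, the type ordinary if $V_u$ is ordinary, and supersingular otherwise.

Let $F_0$ be an imaginary quadratic field in which $p$ splits. It is not contained in~$FL_0$, since $p$ is inert in every imaginary quadratic subfield of that field. Put $F_1=FF_0$ and $L=F_1L_0$. Then $L/F_1$ is cyclic of degree~$d$, and is totally split above~$p$. Each $u\mid p$ splits in $F_1$ into two places $v,v^c$ \emph{of the same type}, and each of these is induced by two embeddings $F_1\to\Qpbar$.

We can therefore choose a set $\Phi\subset\Hom(F_1,\Qpbar)$, containing exactly one of $\tau,\tau c$ for each~$\tau$, as follows. If $u$ is ordinary, take both embeddings which induce~$v$. If $u$ is supersingular, take one embedding which induces $v$ and the conjugate of the other. For every place $v\mid p$ of~$F_1$, let $x_v$ be a crystalline character of $G_{F_{1,v}}$ with weight $1$ at the embeddings in $\Phi$ and weight $0$ at the others. Put $U_v=x_v\oplus\varepsilon^{-1}x_v^{-1}$. By construction, for $v\mid u$, the diagonal representation $U_v$ is ordinary if and only if $V_u$ is.

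\medskip
\emph{Step 2: the characters.} Let $\kappa_1,\dots,\kappa_d$ be the embeddings $L_0\to\Q_p$. For $\tau:L\to\Qpbar$ with $\tau|_{L_0}=\kappa_j$, write $a_\tau$ and $m$ for the integers $a_{\tau|_F}$ and $m_{\tau|_F}$. In the notation of \eqref{eq:Am}, put
\[
h(\tau)=(1-n)a_\tau+\begin{cases}e_{m,j}&\text{if }\tau|_{F_1}\in\Phi,\\ e_m-e_{m,j}&\text{otherwise.}\end{cases}
\]
Define $h'(\tau)$ by the same formula with $(a_\tau,m)$ replaced by $(0,1)$. By \eqref{eq:weights}, the sums
\[
h(\tau)+h(\tau c)=nd-1-(n-1)w,\qquad h'(\tau)+h'(\tau c)=n(d-1)
\]
are independent of~$\tau$. As $L$ is an imaginary CM field, there are thus algebraic characters $\psi,\psi':G_L\to\Zpbar^\times$ with Hodge--Tate weights $h,h'$.

Choose an odd prime $q\ne p$ which splits completely in $L$ and does not lie below~$S$. Choose a quadratic character $\theta$ of $G_L$ which is ramified at exactly one place above~$q$. Twisting by Teichm\"uller lifts, we may assume that $\psi$ and $\psi'$ both reduce to~$\theta$. Write $\Ind$ for induction from $G_L$ to~$G_{F_1}$. Comparing weights and using (L2), we find for $v\mid u\mid p$ that
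\begin{equation}\label{eq:ind}
(\Ind\psi)_v\approx\alpha_u^{1-n}\otimes A_{m_u}(U_v),\qquad(\Ind\psi')_v\approx A_1(U_v).
\end{equation}
Put
\[
\rho=\Sym^{n-1}r|_{G_{F_1}}\otimes\Ind\psi.
\]

\medskip
\emph{Step 3: $\rhobar$ has large image.} Since $p$ is unramified in~$L$, we have $\epsbar(G_L)=\F_p^\times$ and $[L(\zeta_p):F_1(\zeta_p)]=d$. Since $\SL_2(\F_p)$ is perfect and $L(\zeta_p)/F$ is abelian, $\rbar(G_{L(\zeta_p)})$ still contains a conjugate of $\SL_2(\F_p)$. So the representations $\Sym^{n-1}\rbar\otimes\theta^g$ of $G_{L(\zeta_p)}$, for $g\in\Gal(L/F_1)$, are irreducible. They are pairwise non-isomorphic, as they ramify at different places above~$q$. Mackey's criterion gives condition (a) of Definition~\ref{df:large}.

For (b), let $\Gamma$ be the closed subgroup of $G_L$ generated by squares. It is normal in~$G_\Q$, and $\Ind\theta$ is trivial on it. By Dickson's classification, the projective image of $\rbar|_{G_L}$ is $\PSL_2(k)$ or $\PGL_2(k)$ for some $k\subset\F_{p^2}$. So the projective image of $\Gamma$ is the non-abelian simple group $\PSL_2(k)$. Let $\Gamma'\subset\Gamma$ be the subgroup of those $\sigma$ for which $\rbar(g\sigma g^{-1})$ is scalar for all $g\in G_\Q$. Then $\Gamma/\Gamma'$ is a subdirect product of finitely many copies of $\PSL_2(k)$, and hence is perfect. Therefore $\epsbar(\Gamma')=\epsbar(\Gamma)=(\F_p^\times)^2\ne1$, which proves~(b).

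Fix a finite Galois extension $D/\Q$ containing~$L(\zeta_p)$, such that $\rbar$ and $\theta$ are trivial on~$G_D$. We shall construct CM fields $F_1\subset F_2\subset F_3\subset F_4$, Galois over~$\Q$, with $F_{i+1}$ linearly disjoint from $DF_i$ over~$F_i$. Then $\rhobar|_{G_{F_4}}$ has large image, and $F'=LF_4$ is cyclic of degree $d$ over~$F_4$.

\medskip
\emph{Step 4: the abelian surface.} The determinant of $\cR$ comes from an algebraic Hecke character of weight~$2w$. So $Q_v(0)\cdot c(Q_v(0))=q_v^{2w}$ for $v\notin S$ and every complex conjugation $c$ of~$M$. The Frobenius at $\lambda$ is such a~$c$, so the norm of $\det\rbar(\mathrm{Frob}_v)$ from $\F_{p^2}$ to $\F_p$ is a square. An element of $\F_{p^2}^\times$ with square norm is a square, and hence $\epsbar\det\rbar$ takes values in $(\F_{p^2}^\times)^2$.

The obstruction to writing $\epsbar\det\rbar|_{G_{F_1}}$ as the square of an $\F_{p^2}^\times$-valued character lies in $H^2(F_1,\pm1)=\mathrm{Br}(F_1)[2]$. It dies in any extension which has even local degrees above the finitely many places where it is non-zero. By Lemma~\ref{lem:fields}, we can thus find $F_2$ and $\overline\eta:G_{F_2}\to\F_{p^2}^\times$ with $\det(\rbar\otimes\overline\eta)=\epsbar^{-1}$. Let $\eta$ be the Teichm\"uller lift of~$\overline\eta$.

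Apply Proposition~\ref{prop:surface} to $\rbar\otimes\overline\eta$ over~$F_2$. The places above $p$ have the types given in Step~1, those above $\Sigma$ are toric, and all others are good. We obtain $F_3$ and an RM surface $B/F_3$. Its first cohomology is a compatible system $\cR_B$ of rank $2$ with coefficients in $N$ and weights $\{0,1\}$. Let $r_B$ be its $p$-adic member, and put $r'=r_B\otimes\eta^{-1}$. Then:
\begin{enumerate}
\item[(B1)] $\rbar'\cong\rbar|_{G_{F_3}}$.
\item[(B2)] Above a place $v\mid p$ of~$F_1$, the representation $r'$ is potentially crystalline of weight~$0$, and it is ordinary if and only if $U_v$ is. So $r'\approx U_v$ there, by (L4).
\item[(B3)] At a place not dividing~$p$, the representation $r'$ is potentially unramified if and only if $r$ is, by the criterion of N\'eron--Ogg--Shafarevich. Its Weil--Deligne representation is pure, by the theorems of Weil and Grothendieck on abelian varieties.
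\end{enumerate}
By (B1), the projective image of $\rbar_B$ contains $\PSL_2(\F_p)$, so $r_B$ is neither reducible nor induced. By Lemma~\ref{lem:rank2}, $\cR_B$ is strongly irreducible. Theorem~\ref{thm:ACC} now gives $F_4$ and a cuspidal representation $\pi_B$ of $\GL_n(\A_{F_4})$ of weight~$0$ attached to $\Sym^{n-1}\cR_B|_{G_{F_4}}$.

We claim that $\pi_B$ is potentially unramified at each finite place $v$ not above~$\Sigma$, including those above~$p$. Apply \eqref{eq:varma} to a member of $\cR_B$ whose residue characteristic is prime to~$v$. As $B$ is good at~$v$, the Frobenius eigenvalues on $\rec(\pi_{B,v})$ all have the same absolute value. A non-zero monodromy operator would produce two eigenvalues with ratio~$q_v$, so the claim follows.

\medskip
\emph{Step 5: the congruence.} From now on all representations are restricted to~$G_{F_4}$. Put
\[
\rho'=\Sym^{n-1}r'\otimes\Ind\psi'=\Ind_{G_{F'}}^{G_{F_4}}\bigl(\Sym^{n-1}r_B\otimes\eta^{1-n}\psi'\bigr).
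\]
We check the hypotheses of Theorem~\ref{thm:alt} for $\rho$ and~$\rho'$, in dimension~$nd$.
\begin{enumerate}
\item We have $\rhobar\cong\rhobar'$ by (B1) and the choice of $\psi,\psi'$. The image is large by Step~3.
\item Base change $\pi_B$ to $F'$ and twist it by the Hecke character of $\eta^{1-n}\psi'$. The result has $H_\tau=\{h'(\tau),\dots,h'(\tau)+n-1\}$. As $\tau$ runs over the extensions of an embedding of~$F_4$, the integer $h'(\tau)$ runs over $0,n,\dots,(d-1)n$. By Lemma~\ref{lem:ind}(1), $\rho'\cong r_\iota(\pi)$ with $\pi$ of weight~$0$ and potentially unramified away from~$\Sigma$.
\item Above a place $v\mid p$ of~$F_1$, Proposition~\ref{prop:local} and \eqref{eq:ind} give $\rho\approx\Sym^{nd-1}U_v$. By (B2), the same proposition with $m=1$ gives $\rho'\approx\Sym^{nd-1}U_v$.
\item Away from~$p$, the representations $\Ind\psi$ and $\Ind\psi'$ are potentially unramified and pure. So this hypothesis follows from (B3) and Lemma~\ref{lem:away}.
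\end{enumerate}
We conclude that $\rho=\Ind_{G_{F'}}^{G_{F_4}}(\Sym^{n-1}r\otimes\psi)$ is automorphic. Applying Lemma~\ref{lem:ind}(2) and untwisting by~$\psi$, we obtain
\[
\Sym^{n-1}r|_{G_{F'}}\cong r_\iota(\Pi),
\]
where $\Pi$ is potentially unramified away from~$\Sigma$.

By the Chebotarev density theorem, every member of $\Sym^{n-1}\cR|_{G_{F'}}$ is attached to~$\Pi$. Let $v$ be a finite place of $F'$ not above~$S$, and apply \eqref{eq:varma} to a member whose residue characteristic is prime to~$v$. It shows that the semisimplified parameter of $\Pi_v$ is unramified, with the required characteristic polynomial. The monodromy operator is zero because $\Sigma\subset S$, so $\Pi_v$ is unramified. Thus $\Sym^{n-1}\cR|_{G_{F'}}$ is automorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose first that $\cR$ is strongly irreducible. It remains to prove purity, which we do as in \cite[Cor.~7.1.13]{ACC}. Fix $v\notin S$ and an embedding $M\to\C$, and let $\alpha,\beta\in\C$ be the roots of~$Q_v$. Considering the determinant gives $|\alpha\beta|=q_v^w$.

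Given $n\ge2$, take $F'$ and $\Pi$ as in Theorem~\ref{thm:main}, and a place $v'\mid v$ of residue degree~$f$. The representation $\Pi_{v'}$ is unramified, generic and essentially unitary. By the bound of Jacquet and Shalika \cite[Cor.~2.5]{JS81}, the ratio of any two of its Satake parameters has absolute value less than $q_{v'}=q_v^f$. Hence
\[
q_v^{-1}<|\alpha/\beta|^{n-1}<q_v.
\]
Letting $n\to\infty$ gives $|\alpha|=|\beta|=q_v^{w/2}$.

If $\cR$ is not strongly irreducible, then by Lemma~\ref{lem:rank2} it is induced from an algebraic Hecke character $\chi$ of a quadratic extension. It is pure because $\chi$ is, and the determinant shows that the weight is~$w$. Let $\chi'$ be the conjugate of~$\chi$ over~$F$. Then $\Sym^{n-1}\cR$ is the sum of the systems induced from $\chi^{n-1-i}(\chi')^i$ for $0\le i<(n-1)/2$, together with one algebraic character if $n$ is odd. The weights of the $i$th induced system differ by $(n-1-2i)m_\tau\ne0$. So automorphic induction attaches to it a regular algebraic cuspidal representation.
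\end{proof}

\section{Applications}

Let $F$ be an imaginary CM field and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. By \cite[Lem.~7.1.10]{ACC}, its Galois representations form an irreducible very weakly compatible system~$\cR_\pi$, with $S$ the set of places where $\pi$ ramifies and $H_\tau=H_\tau(\pi)$. Clozel's purity lemma \cite[Lem.~4.9]{Clo} gives an integer $w$ with $H_{\tau c}=w-H_\tau$ for all~$\tau$. So Theorem~\ref{C} applies to~$\cR_\pi$.

\subsection{The Ramanujan conjecture}

\begin{thm}\label{thm:ram}
For every finite place~$v$, the representation $\pi_v$ is essentially tempered.
\end{thm}

\begin{proof}
For unramified~$\pi_v$, this is the purity of~$\cR_\pi$. If $\pi_v$ is essentially square-integrable, there is nothing to prove. Otherwise $\pi_v$ is the principal series attached to characters $\chi_1,\chi_2$, and we must show that $|\chi_1|=|\chi_2|$. By Lemmas~\ref{lem:fields} and~\ref{lem:bc}, there is a soluble CM extension over which $\pi$ remains cuspidal and the $\chi_i$ become unramified. The unramified case over that field gives the equality.
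\end{proof}

\subsection{The Sato--Tate conjecture}
Let $\pi^u$ be the twist of $\pi$ by a real power of $|\det|$ whose central character $\omega$ is unitary. Put $\ST(\pi)=\{g\in\mathrm U(2):(\det g)^a=1\}$ if $\omega$ has finite order~$a$, and $\ST(\pi)=\mathrm U(2)$ otherwise. By Theorem~\ref{thm:ram}, for $v\notin S$ the Satake parameter of $\pi^u_v$ determines a conjugacy class $[\pi_v]$ in $\ST(\pi)$.

\begin{thm}\label{thm:st}
Suppose that $\pi$ does not have CM, that is, it is not automorphically induced from a quadratic extension. Then the classes $[\pi_v]$, ordered by~$q_v$, are equidistributed for the Haar probability measure of $\ST(\pi)$.
\end{thm}

\begin{proof}
By Serre's criterion \cite[Ch.~I, Appendix]{Ser}, it suffices to prove the following. For each non-trivial irreducible representation $\xi$ of $\ST(\pi)$, the Euler product
\[
L(s,\xi)=\prod_{v}\det\bigl(1-q_v^{-s}\xi([\pi_v])\bigr)^{-1},
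\]
with finitely many factors omitted, continues to a holomorphic non-vanishing function on $\operatorname{Re}s\ge1$. We can write $\xi=\Sym^k\otimes\det^b$.

If $k=0$, then $L(s,\xi)$ is the $L$-function of the non-trivial unitary Hecke character~$\omega^b$. Since $\pi$ is algebraic, $\omega$ is trivial on $\R_{>0}\subset F_\infty^\times$. So $\omega^b$ is not of the form $|\cdot|^{it}$, and the claim is Hecke's theorem.

Suppose that $k\ge1$. By Lemma~\ref{lem:rank2}, $\cR_\pi$ is strongly irreducible. By Theorem~\ref{thm:main}, $\Sym^k\cR_\pi$ becomes automorphic over a Galois CM extension $F'/F$. Brauer's theorem writes the trivial character of $\Gal(F'/F)$ as $\sum_in_i\Ind\chi_i$, where $\chi_i$ is a character of a soluble subgroup $\Gal(F'/F_i)$. The fields $F_i$ are CM, so $\Sym^kr_\iota(\pi)|_{G_{F_i}}$ is automorphic by Lemma~\ref{lem:bc}. Take the unitary normalization of the corresponding representation, and twist it by $\chi_i\cdot(\omega^b\circ\mathbf N_{F_i/F})$. This gives a unitary cuspidal representation $\Pi_i$ of $\GL_{k+1}(\A_{F_i})$, and up to finitely many Euler factors
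\[
L(s,\xi)=\prod_iL(s,\Pi_i)^{n_i}.
\]
Each factor is holomorphic and non-zero on $\operatorname{Re}s\ge1$, by \cite{JS76}.
\end{proof}

If the traces of the $[\pi_v]$ are real, then by equidistribution the trace is real on all of $\ST(\pi)$, which forces $\ST(\pi)=\mathrm{SU}(2)$. This gives the last assertion of Theorem~\ref{B}.

\begin{thebibliography}{BCGNT25}

\bibitem[AC89]{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton, 1989.

\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[AN20]{AN} P.~Allen and J.~Newton, \emph{Monodromy for some rank two Galois representations over CM fields}, Doc. Math. 25 (2020).

\bibitem[BCGNT25]{BCGNT} G.~Boxer, F.~Calegari, T.~Gee, J.~Newton and J.~Thorne, \emph{The Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, Forum Math. Pi 13 (2025); arXiv:2309.15880.

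\bibitem[BLGG11]{BLGG} T.~Barnet-Lamb, T.~Gee and D.~Geraghty, \emph{The Sato--Tate conjecture for Hilbert modular forms}, J. Amer. Math. Soc. 24 (2011).

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLGHT11]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[CG18]{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Clo90]{Clo} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

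\bibitem[CN23]{CN} A.~Caraiani and J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gee06]{Gee} T.~Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006).

\bibitem[Har09]{Har} M.~Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, in: Algebra, arithmetic, and geometry II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[JS76]{JS76} H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[JS81]{JS81} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[KA79]{KA} S.~Kleiman and A.~Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

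\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Mat23]{Mat} K.~Matsumoto, \emph{On the potential automorphy and the local-global compatibility for the monodromy operators at $p\ne l$ over CM fields}, arXiv:2312.01551.

\bibitem[MB89]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MT23]{MT} K.~Miagkov and J.~Thorne, \emph{Automorphy lifting with adequate image}, Forum Math. Sigma 11 (2023).

\bibitem[Rap78]{Rap} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem[Ser68]{Ser} J.-P.~Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

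\bibitem[Sno09]{Sno} A.~Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.

\bibitem[Tay02]{Tay02} R.~Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[Tay08]{Tay08} R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Tho12]{Tho} J.~Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, with an appendix by R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, J. Inst. Math. Jussieu 11 (2012).

\bibitem[Var24]{Var} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).

\end{thebibliography}

\end{document}
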